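\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Proof}{\noindent{\bf Proof.\ }}
\newcommand{\Remark}{\noindent{\it Remark.\ }}
\newcommand{\qeda}{\hfill$\square$\medskip}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}{\bf\Large Stationary measures of asymmetric exclusion processes\\[2mm] with long jumps in any dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine all the stationary measures of the exclusion process on $\Z^d$, $d\geq1$, whose jump rates satisfy
$$p(x,y)\asymp|x-y|^{-d-\alpha},\qquad \sum_yp(x,y)=\sum_yp(y,x),$$
with $0<\alpha<1$. The rates need not be symmetric or translation invariant. We prove that the stationary measures are exactly the mixtures of homogeneous Bernoulli measures. More precisely, from any initial configuration, the law at time $t$ in any box of radius $t^\gamma$ is within $Ct^{-\gamma}$ of a Bernoulli measure in total variation. We also show that the process converges to the Bernoulli measure of density $\rho$ from every configuration with asymptotic density $\rho$. The main tool is a coupling under which two configurations that are ordered on average become ordered site by site in a macroscopic box.
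\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the stationary measures and the large time behaviour of the {\it exclusion process with long jumps}. This is the Feller process $(\eta_t)$ on $X=\{0,1\}^{\Z^d}$, $d\geq1$, with generator
\begin{equation}\label{gen}
Lf(\eta)=\sum_{x\neq y}p(x,y)\,\eta(x)(1-\eta(y))\left(f(\eta^{x,y})-f(\eta)\right),
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. We always assume that, for some $\alpha\in(0,1)$ and $\Lambda\geq1$,
\begin{equation}\label{H1}
\Lambda^{-1}|x-y|^{-d-\alpha}\leq p(x,y)\leq\Lambda|x-y|^{-d-\alpha}\qquad\forall\,x\neq y.
\end{equation}
Thus the length of a jump has infinite mean. (This is not the long-range exclusion process of \cite{AG}, where a particle walks until it finds a vacant site.)

Here $|\cdot|$ is the sup norm, $B_r(y)=\{x\in\Z^d:|x-y|\leq r\}$ and $B_r=B_r(0)$. We denote by $S(t)$ the semigroup of the process and by $\nu_\rho$ the Bernoulli product measure of density $\rho$. For $R\geq1$ and a bounded function $f$ on $\Z^d$ we set
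\begin{equation}\label{weight}
\Phi_R(x)=\left(1+\frac{|x|}{R}\right)^{-d-\alpha},\qquad Z_R=\sum_x\Phi_R(x),\qquad \av{f}_R=\frac1{Z_R}\sum_x\Phi_R(x)f(x).
\end{equation}
Note that $Z_R$ is of order $R^d$. We also fix $\beta=(1-\alpha)/8$. All our results rest on the following one, which requires nothing more than (\ref{H1}).\medskip

\noindent{\bf Theorem A} {\it There exist $\varepsilon_0\in(0,1)$ and $R_0\geq1$, depending only on $d,\alpha,\Lambda$, and for each $R\geq R_0$ a Markovian coupling $(\eta_t,\xi_t)$ of two copies of the process, with the following property. If $R^{-\beta}\leq\delta\leq1$ and
\begin{equation}\label{hypA}
\av{\xi_0-\eta_0}_R\geq\delta,\qquad\av{(\eta_0-\xi_0)_+}_R\leq\varepsilon_0\delta,
\end{equation}
then at time $T=R^\alpha$, with probability at least $1-R^{-\beta}$,
\begin{equation}\label{conA}
\eta_T(x)\leq\xi_T(x)\quad\forall\,x\in B_{R/2},\qquad\text{and}\qquad\av{(\eta_T-\xi_T)_+}_R\leq\delta.
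\end{equation}}

The description of all the stationary measures has been a basic problem on the exclusion process since Spitzer introduced it \cite{Sp}. For symmetric rates it was solved by Liggett and Spitzer by means of duality, see \cite[Section VIII.1]{Li}. This tool is lost in the asymmetric case. For irreducible translation invariant rates, Liggett \cite{Li76} proved by coupling that the stationary measures {\it which are translation invariant} are mixtures of the $\nu_\rho$. He also proved that there are no others if $d=1$ and the jumps have mean zero. For $d=1$ and jumps with a finite nonzero mean, Bramson, Liggett and Mountford \cite{BLM} showed that the only other possible extremal stationary measures are the translates of a single profile measure. Bramson and Mountford \cite{BM} constructed such a measure when the range is finite. These one-dimensional results all require a finite first moment.

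The problem in higher dimensions was taken up by Bramson and Liggett \cite{BL}, who describe it as ``largely a mystery''. They found the stationary product measures, some of which are neither homogeneous nor reversible. They also obtained partial results on measures that are invariant under the translations orthogonal to a given vector. Exclusion processes on strips are studied in \cite{ABBS}. For long asymmetric jumps with $\alpha<1$, Sethuraman and Shahar \cite{SS} proved that the hydrodynamic limit points are weak solutions of a nonlocal equation of Burgers type. We know of no complete description of the stationary measures in the literature for an irreducible, non-symmetric, translation invariant kernel, either when $d\geq2$ or when $d=1$ and the mean is infinite.\medskip

In the second part of the paper we give such a description, in every dimension, for the rates which satisfy (\ref{H1}) and are {\it balanced}:
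\begin{equation}\label{H2}
\sum_{y\neq x}p(x,y)=\sum_{y\neq x}p(y,x)\qquad\forall\,x\in\Z^d.
\end{equation}
Translation invariant rates are always balanced. Under (\ref{H2}) every $\nu_\rho$ is stationary. Indeed, after dividing $p$ by a constant and adding diagonal terms we get a doubly stochastic matrix, and \cite[Theorem VIII.2.1(a)]{Li} applies. We first prove that local equilibrium sets in at a rate which does not depend on the initial configuration.\medskip

\noindent{\bf Theorem B} {\it Assume (\ref{H1}) and (\ref{H2}). There exist $C,\gamma>0$, depending only on $d,\alpha,\Lambda$, such that for every $\eta_0\in X$, $x\in\Z^d$ and $t\geq1$,
\begin{equation}\label{conB}
\left\|\left(\delta_{\eta_0}S(t)-\nu_{\rho}\right)\big|_{B_{t^\gamma}(x)}\right\|_{TV}\leq Ct^{-\gamma},\qquad\text{where }\ \rho=\E^{\eta_0}\eta_t(x).
\end{equation}}

The classification follows. No invariance under translations is imposed on the measures.\medskip

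\noindent{\bf Theorem C} {\it Assume (\ref{H1}) and (\ref{H2}).\smallskip

\noindent(i) A probability measure on $X$ is stationary if and only if it has the form $\int_0^1\nu_\rho\,\varpi(d\rho)$ for some probability measure $\varpi$ on $[0,1]$.\smallskip

\noindent(ii) For any probability measure $\mu$ on $X$, all the weak limit points of $\mu S(t)$ as $t\to\infty$ have this form.\smallskip

\noindent(iii) For $\eta_0\in X$, $\delta_{\eta_0}S(t)$ converges weakly to $\nu_\rho$ if and only if $\E^{\eta_0}\eta_t(0)\to\rho$.}\medskip

For example, take any translation invariant kernel of finite range and add $\varepsilon|x-y|^{-d-\alpha}$ to it. However small $\varepsilon>0$ is, none of the inhomogeneous stationary measures of \cite{BM,BL} has a counterpart for the new process.

The criterion in (iii) can be checked under a weak assumption. Let $Q_\ell(z)=\ell z+\{0,\dots,\ell-1\}^d$. We say that $\eta_0$ has {\it asymptotic density} $\rho$ if
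\begin{equation}\label{dens}
\lim_{\ell\to\infty}\ \ell^{-d}\sum_{x\in Q_\ell(z)}\eta_0(x)=\rho\qquad\text{for each fixed }z\in\Z^d.
\end{equation}

\noindent{\bf Theorem D} {\it Assume (\ref{H1}) and (\ref{H2}). If $\eta_0$ has asymptotic density $\rho$, then $\delta_{\eta_0}S(t)$ converges weakly to $\nu_\rho$ as $t\to\infty$.}\medskip

For convergence theorems in dimension one with jumps of finite nonzero mean, see Bahadoran and Mountford \cite{BaM}. Our results do not cover $\alpha\geq1$, and in particular they leave open the finite range problem of \cite{BL}. The lower bound in (\ref{H1}) cannot simply be dropped: if $p(x,y)=0$ whenever $y_1<x_1$, the indicator function of $\{x_1\geq0\}$ is an absorbing configuration.\medskip

The main difficulty in Theorem A is that, under the basic coupling of \cite{Li76}, distant sites where $\eta>\xi$ keep sending discrepancies into $B_{R/2}$. However, by (\ref{hypA}) and (\ref{H1}), each site of $B_R$ where the two configurations agree receives discrepancies of the opposite sign at a larger rate. We make the two kinds of arrival simultaneous, so that they cancel. Couplings in which the two copies make different jumps at the same time were developed by Gobron and Saada \cite{GS} in order to characterize attractiveness. The iterations over scales follow the pattern of the regularity theory for nonlocal equations, see Silvestre \cite{Si} and Caffarelli, Chan and Vasseur \cite{CCV}. We carry them out directly on the particle system, and no hydrodynamic limit is used.

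Throughout, $C$ and $c$ are positive constants which depend only on $d,\alpha,\Lambda$ and may change from line to line. We write $f(\varphi)=\sum_xf(x)\varphi(x)$ for a function $\varphi$, and $f(A)=\sum_{x\in A}f(x)$ for a set $A$.

\section{Ordering of two processes with general rates}

\subsection{Construction of the coupling}

For a pair $(\eta,\xi)$ we set
$$u=(\eta-\xi)_+,\qquad v=(\xi-\eta)_+,\qquad W=\{y:\eta(y)=\xi(y)\}.$$
A site where $u=1$ carries an {\it excess}, and a site where $v=1$ carries a {\it deficit}. For $y\in W$ and $x\neq y$, let
$$\hat p(x,y)=p(x,y)\ \text{ if }\eta(y)=0,\qquad\hat p(x,y)=p(y,x)\ \text{ if }\eta(y)=1.$$
Then $\hat p$ obeys the bounds (\ref{H1}). If $x\notin W$ and $y\in W$, exactly one of the two configurations allows a jump between $x$ and $y$. This jump has rate $\hat p(x,y)$ and carries the discrepancy from $x$ to $y$ without changing its sign. We call it the {\it transfer} from $x$ to $y$. The transfer of an excess to $y$ and the transfer of a deficit to $y$ are jumps of different configurations.

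Let $K\subset\Z^d$ be finite. For $y\in W\cap K$ we define
$$I_+(y)=\sum_{x\in K}\hat p(x,y)u(x),\qquad I_-(y)=\sum_{x\in K}\hat p(x,y)v(x),\qquad m(y)=\min\{I_+(y),I_-(y)\}.$$
The coupled process has the following transitions, with the convention $0/0=0$.\smallskip

\noindent(a) If $x,y\in W$, $\eta(x)=1$ and $\eta(y)=0$, both configurations jump from $x$ to $y$ at rate $p(x,y)$.\smallskip

\noindent(b) If $u(x)=v(y)=1$, then $\eta$ jumps from $x$ to $y$ at rate $p(x,y)$, and $\xi$ jumps from $y$ to $x$ at rate $p(y,x)$. Either jump removes both discrepancies.\smallskip

\noindent(c) If $x\notin W$ and $y\in W$, the transfer from $x$ to $y$ occurs alone at rate $\hat p(x,y)$. When $x,y\in K$, this rate is multiplied by $1-m(y)/I_+(y)$ for an excess, and by $1-m(y)/I_-(y)$ for a deficit.\smallskip

\noindent(d) If $x,x',y\in K$, $y\in W$ and $u(x)=v(x')=1$, the transfers from $x$ to $y$ and from $x'$ to $y$ occur simultaneously at rate
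$$\hat p(x,y)\,\hat p(x',y)\,\frac{m(y)}{I_+(y)I_-(y)}.$$
After this transition the three sites $x,x',y$ belong to $W$.\smallskip

For $K=\emptyset$ this is the basic coupling. In general it differs from the basic coupling by finitely many rates, which depend only on the sites of $K$. By the standard construction \cite[Theorem I.3.9]{Li}, these rates define a Feller process. Its generator $\CL$ is defined on all continuous functions whose oscillations in the single coordinates are summable. Adding (c) and (d), each transfer occurs at total rate $\hat p(x,y)$. Hence $\CL$ acts as $L$ on functions of $\eta$ alone and on functions of $\xi$ alone, and both marginals are exclusion processes with generator (\ref{gen}).

For a summable function $\varphi\geq0$ we read off from (b), (c) and (d) that
\begin{equation}\label{drift}
\CL u(\varphi)=\sum_x\sum_{y\in W}u(x)\hat p(x,y)\left(\varphi(y)-\varphi(x)\right)-\sum_{y\in W\cap K}\varphi(y)m(y)-\mathcal A(\varphi),
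\end{equation}
where
$$\mathcal A(\varphi)=\sum_{x\neq y}\varphi(x)u(x)v(y)\left(p(x,y)+p(y,x)\right)\geq0.$$

\subsection{Weighted estimates}

The weight $\Phi_R$ comes from the theory of fractional diffusion \cite{BV}. Its use in two-sided Gronwall inequalities, as in Step 1 of Section 2.3, appears in \cite{BSV} and \cite{CV}.

\begin{lemma}\label{Lw}
For $R\geq1$ and any finite set $K$, with $w=\xi-\eta$,
\begin{align}
\CL u(\Phi_R)&\leq CR^{-\alpha}u(\Phi_R)-\mathcal A(\Phi_R),\label{w1}\\
|\CL w(\Phi_R)|&\leq CR^{-\alpha}\left(w(\Phi_R)+2u(\Phi_R)\right).\label{w2}
\end{align}
\end{lemma}
\Proof We claim that
\begin{equation}\label{w0}
\sum_{y\neq x}|x-y|^{-d-\alpha}|\Phi_R(y)-\Phi_R(x)|\leq CR^{-\alpha}\Phi_R(x).
\end{equation}
Let $\varrho=R+|x|$. If $|y-x|\leq\varrho/2$, then $|\Phi_R(y)-\Phi_R(x)|\leq C\Phi_R(x)|y-x|/\varrho$. Since $\alpha<1$, these sites contribute at most $C\varrho^{-\alpha}\Phi_R(x)$. The other sites contribute at most $C\varrho^{-\alpha}\Phi_R(x)+C\varrho^{-d-\alpha}Z_R$, and $\varrho^{-d-\alpha}R^d=R^{-\alpha}\Phi_R(x)$. This proves (\ref{w0}), and (\ref{w1}) follows from (\ref{drift}). Next,
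$$\CL w(\Phi_R)=\sum_{x\neq y}p(x,y)\left(\Phi_R(y)-\Phi_R(x)\right)\left[\xi(x)(1-\xi(y))-\eta(x)(1-\eta(y))\right].$$
The bracket is bounded in absolute value by $|w(x)|+|w(y)|$, and $|w|=w+2u$. Hence (\ref{w0}) gives (\ref{w2}).\qeda

\begin{lemma}\label{Lm}
Let $0\leq\varphi\leq2^{d+\alpha}\Phi_R$ and let $F$ be $u(\varphi)$ or $w(\varphi)$. The martingale $M_t=F_t-F_0-\int_0^t\CL F_{t'}\,dt'$ satisfies
$$\Pb\Big(\sup_{t\leq R^\alpha}|M_t|>R^{d-3\beta}\Big)\leq CR^{-2\beta}.$$
\end{lemma}
\Proof A transition changes at most three sites. The total rate of the transitions which change a given site is at most $C$, because this is true for each marginal. Hence the predictable quadratic variation of $M$ grows at rate at most $C\sum\varphi^2\leq CR^d$. Since $d+\alpha\leq2d-8\beta$, Doob's inequality gives the result.\qeda

We shall use the following pathwise form of Gronwall's lemma. Suppose that $F_t=F_0+\int_0^tb+M_t$ with $|M_t|\leq N$ on $[0,T]$, and let $\lambda>0$, $H\geq0$ and $0\leq t_0\leq t\leq T$. Then
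\begin{align}
b\leq\lambda F\ \text{ on }[t_0,t]\quad&\Longrightarrow\quad F_t\leq e^{\lambda(t-t_0)}(F_{t_0}+2N),\label{G1}\\
b\leq-\lambda F+H\ \text{ on }[t_0,t]\quad&\Longrightarrow\quad F_t\leq e^{-\lambda(t-t_0)}F_{t_0}+H/\lambda+4N.\label{G2}
\end{align}
Both follow by considering the absolutely continuous function $F_t-(M_t-M_{t_0})$.\medskip

From now until the end of this section, $K$ is a finite set containing $B_{2R}$, so large that
\begin{equation}\label{K}
\sum_{x\notin K}\Phi_R(x)\leq1,\qquad\Lambda\sum_{y\in B_R}\sum_{x\notin K}|x-y|^{-d-\alpha}\leq R^{-2}.
\end{equation}
For $\ell\geq1$ we put
$$J_\ell(y)=\sum_xu(x)\max\{\ell,|x-y|\}^{-d-\alpha}.$$
The next lemma is the key point. Where $J_\ell$ is small compared with $I_-$, the jumps of excesses longer than $\ell$ are cancelled, and excesses disappear at a rate of order $\ell^{-\alpha}$.

\begin{lemma}\label{Lk}
There exists $\sigma\in(0,1)$, depending only on $d,\alpha,\Lambda$, with the following property. Let $1\leq\ell\leq h$, $r\geq0$, $r+h\leq R$ and $0<s\leq\ell^{-\alpha}/2$. Set
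$$\psi(x)=e^{-\sigma(|x|-r)_+/\ell},\qquad\theta=e^{-\sigma h/\ell},\qquad\varphi=(\psi-\theta)_+,\qquad\lambda=\frac{\ell^{-\alpha}}{4\Lambda}.$$
If the pair $(\eta,\xi)$ satisfies
\begin{equation}\label{hypk}
J_\ell\leq s/\Lambda\ \text{ in }B_{r+h},\qquad I_-\geq s\ \text{ in }W\cap B_{r+h},
\end{equation}
then
\begin{equation}\label{conk}
\CL u(\varphi)\leq-\lambda u(\varphi)+\lambda\theta\,u(B_{2R})+R^{-2}.
\end{equation}
\end{lemma}
\Proof We have $0\leq\varphi\leq1$, and $\varphi$ vanishes outside $B_{r+h}$. Set
$$\Theta(x)=\sum_{0<|y-x|\leq\ell}|x-y|^{-d-\alpha}|\varphi(y)-\varphi(x)|,$$
and for $y\in W\cap B_{r+h}$,
$$I'(y)=\sum_{x\in K,\ |x-y|>\ell}\hat p(x,y)u(x),\qquad I''(y)=\Lambda^{-1}\ell^{-d-\alpha}u(B_\ell(y)).$$
We split the first sum in (\ref{drift}) according to whether $|x-y|\leq\ell$ or not. By (\ref{K}) it is at most
$$\Lambda u(\Theta)+\sum_{y\in W}\varphi(y)I'(y)+R^{-2}.$$
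Since $B_\ell(y)\subset K$, we have $I'+I''\leq I_+$. Moreover $I'+I''\leq\Lambda J_\ell\leq s\leq I_-$ by (\ref{hypk}). Therefore $m\geq I'+I''$ in $W\cap B_{r+h}$, and the terms containing $I'$ cancel. Keeping only the pairs with $|x-y|\leq\ell$ in $\mathcal A(\varphi)$, we obtain
$$\CL u(\varphi)\leq\Lambda u(\Theta)+R^{-2}-\Lambda^{-1}\ell^{-d-\alpha}\sum_xu(x)\Big[\sum_{y\in W\cap B_\ell(x)}\varphi(y)+\varphi(x)v(B_\ell(x))\Big].$$
Now we use $\varphi(y)\geq\varphi(x)-|\varphi(y)-\varphi(x)|$. Every site without an excess belongs to $W$ or carries a deficit, so
$$\CL u(\varphi)\leq2\Lambda u(\Theta)+R^{-2}-\Lambda^{-1}\ell^{-d-\alpha}\sum_xu(x)\varphi(x)\left[\,|B_\ell|-u(B_\ell(x))\right].$$
We have $|B_\ell|\geq\ell^d$, while $u(B_\ell(x))\leq\ell^{d+\alpha}J_\ell(x)\leq\ell^d/2$ if $\varphi(x)>0$. Hence the last term is at most $-2\lambda u(\varphi)$.

Finally, if $|y-x|\leq\ell$, then $|\varphi(y)-\varphi(x)|\leq|\psi(y)-\psi(x)|\leq2\sigma\psi(x)|y-x|/\ell$. Since $\alpha<1$, this gives $\Theta\leq C\sigma\ell^{-\alpha}\psi\leq C\sigma\ell^{-\alpha}(\varphi+\theta)$. Also $\Theta=0$ outside $B_{2R}$. For $\sigma$ small we get $2\Lambda u(\Theta)\leq\lambda u(\varphi)+\lambda\theta\,u(B_{2R})$, and (\ref{conk}) follows.\qeda

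\subsection{Proof of Theorem A}

We use the coupling above, with $K$ as in (\ref{K}). We shall choose a large integer $k_0$, then $\varepsilon_0$, and then $R_0$. The constants $C,c$ do not depend on these choices. Let
$$k_1=\Big\lfloor\frac{\beta}{d+2}\log_2R\Big\rfloor,\qquad\ell_k=2^{-k}R,\qquad h_k=2^{-k/2}R,$$
so that $k_1>k_0$ for $R$ large. Define
$$r_{k_0}=R,\quad r_{k+1}=r_k-2h_k,\qquad t_{k_0}=0,\quad t_{k+1}=t_k+h_k^\alpha.$$
For $k_0\leq k\leq k_1$, let $\varphi_k,\theta_k,\lambda_k$ be given by Lemma \ref{Lk} with $(\ell,h,r)=(\ell_k,h_k,r_k-h_k)$. We take $k_0\geq2$ so large that $r_k\geq R/2$, $t_k\leq T$ and $\theta_k\leq1/2$ for all $k\geq k_0$. Then
\begin{equation}\label{par}
\varphi_k\geq\tfrac12\ \text{ in }B_{r_k-h_k},\qquad\theta_k+e^{-\lambda_kh_k^\alpha}\leq2\exp\big(-c\,2^{\alpha k/2}\big).
\end{equation}
Let $\mathcal G$ be the event that the martingales associated with $u(\Phi_R)$, $w(\Phi_R)$ and all the $u(\varphi_k)$ are bounded by $R^{d-3\beta}$ in absolute value on $[0,T]$. By Lemma \ref{Lm},
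\begin{equation}\label{PG}
\Pb(\mathcal G^c)\leq CR^{-2\beta}\log R.
\end{equation}
Note that $R^{-3\beta}\leq R^{-2\beta}\delta\leq\varepsilon_0\delta$ when $R$ is large.\medskip

\noindent{\it Step 1. Deficits arrive everywhere in $B_R$.} On $\mathcal G$, (\ref{hypA}), (\ref{w1}) and (\ref{G1}) give
\begin{equation}\label{S1}
\av{u_t}_R\leq C\varepsilon_0\delta\qquad\forall\,t\leq T.
\end{equation}
For $\varepsilon_0$ small the right-hand side is at most $\delta$. This proves the second assertion of (\ref{conA}) on $\mathcal G$, and it also gives
\begin{equation}\label{S1b}
u_t(B_{2R})\leq C\delta R^d\qquad\forall\,t\leq T.
\end{equation}
Next we apply (\ref{G2}) to $F=-w(\Phi_R)$ with $\lambda=CR^{-\alpha}$. By (\ref{w2}) and (\ref{S1}), on $\mathcal G$ and for $\varepsilon_0$ small,
$$\av{v_t}_R\geq\av{w_t}_R\geq e^{-C}\delta-C\varepsilon_0\delta\geq c\delta\qquad\forall\,t\leq T.$$
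If $y\in W\cap B_R$, then $\hat p(x,y)\geq\Lambda^{-1}(R+|x|)^{-d-\alpha}=\Lambda^{-1}R^{-d-\alpha}\Phi_R(x)$ for all $x\neq y$. By (\ref{K}), there exists $c_*\in(0,1/2]$, depending only on $d,\alpha,\Lambda$, such that on $\mathcal G$ and for $R$ large,
\begin{equation}\label{S1c}
I_-\geq s:=c_*\delta R^{-\alpha}\qquad\text{in }W\cap B_R,\ \text{ at all times }t\leq T.
\end{equation}
This value of $s$ satisfies $s\leq\ell_k^{-\alpha}/2$.\medskip

\noindent{\it Step 2. Descent to smaller scales.} We claim that on $\mathcal G$, for $k_0\leq k\leq k_1$,
\begin{equation}\label{Pk}
J_{\ell_k}\leq(1-2^{1-k})\,s/\Lambda\qquad\text{in }B_{r_k},\ \text{ at all times }t\in[t_k,T].
\end{equation}
Suppose that this holds for some $k<k_1$. By (\ref{S1c}), Lemma \ref{Lk} applies to $\varphi_k$ during $[t_k,T]$. Using (\ref{G2}), (\ref{par}) and (\ref{S1b}), we obtain
$$u_t(\varphi_k)\leq C\delta R^d\exp\big(-c\,2^{\alpha k/2}\big)+CR^{d-3\beta}\qquad\forall\,t\in[t_{k+1},T].$$
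If $y\in B_{r_{k+1}}$, then $B_{\ell_k}(y)\subset B_{r_k-h_k}$. Therefore, at these times,
\begin{align*}
J_{\ell_{k+1}}(y)-J_{\ell_k}(y)&\leq\ell_{k+1}^{-d-\alpha}u_t(B_{\ell_k}(y))\leq2\ell_{k+1}^{-d-\alpha}u_t(\varphi_k)\\
&\leq C\,2^{k(d+2)}\left[\exp\big(-c\,2^{\alpha k/2}\big)+R^{-2\beta}\right]2^{-k}s/\Lambda.
\end{align*}
Recall that $2^{k(d+2)}\leq R^\beta$. We now fix $k_0$ so large that the factor in front of $2^{-k}s/\Lambda$ is at most $1$ for $k_0\leq k<k_1$ and all large $R$. This gives (\ref{Pk}) for $k+1$.

It remains to check the case $k=k_0$. For $y\in B_R$ we have $R+|x|\leq3\cdot2^{k_0}\max\{\ell_{k_0},|x-y|\}$. Hence, by (\ref{S1}),
$$J_{\ell_{k_0}}(y)\leq C2^{k_0(d+1)}R^{-\alpha}\av{u_t}_R\leq C2^{k_0(d+1)}\varepsilon_0\,s.$$
We fix $\varepsilon_0$ so small that this is at most $s/(2\Lambda)$. The claim is proved.\medskip

\noindent{\it Step 3. End of the proof.} Let $k=k_1$. Let $\tau$ be the minimum of $T$ and the first time after $t_k$ at which (\ref{hypk}) fails for the parameters of $\varphi_k$. By Steps 1 and 2, $\tau=T$ on $\mathcal G$. We apply Dynkin's formula to $e^{\lambda_kt}u_t(\varphi_k)$ between $t_k$ and $\tau$, and we use (\ref{conk}) with $u(B_{2R})\leq CR^d$. Since $T-t_k\geq h_k^\alpha$, this gives
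$$\E\left[u_T(\varphi_k);\,\tau=T\right]\leq CR^d\big(e^{-\lambda_kh_k^\alpha}+\theta_k\big)+R^{-2}/\lambda_k\leq CR^{-1}.$$
The last inequality follows from (\ref{par}) and $2^{k}\geq\frac12R^{\beta/(d+2)}$. If there is an excess in $B_{R/2}$ at time $T$, then $u_T(\varphi_k)\geq1/2$. By (\ref{PG}) and Markov's inequality, (\ref{conA}) fails with probability at most $CR^{-2\beta}\log R+CR^{-1}$. This is less than $R^{-\beta}$ for $R$ large.\qeda

\section{The case of balanced rates}

In this section and the next one we assume (\ref{H2}). It is used only through the stationarity of the measures $\nu_\rho$. For $b\in\mathbb R$ we write $\bar b=\min\{\max\{b,0\},1\}$ and $\nu_b=\nu_{\bar b}$.

\subsection{Proof of Theorem B}

The assumptions are preserved when $p$ is translated, so we may take $x=0$. By enlarging $C$, we may also assume that $t$ is larger than a constant depending only on $d,\alpha,\Lambda$. The idea is to trap the process between two Bernoulli measures, and to bring their densities closer as the scale decreases.\medskip

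\noindent{\it Step 1. Choice of the scales.} Let $\kappa=\varepsilon_0/32$ and $\varepsilon_1=\varepsilon_0\kappa/8$. If $q\geq2$, $r\geq q$ and $|y|>r/2$, then $\Phi_{r/q}(y)/Z_{r/q}\leq Cq^{-\alpha}\Phi_r(y)/Z_r$. We can therefore fix $q\geq2$ with $q^{-\alpha}\leq1/2$ such that, for all $r\geq q$,
\begin{equation}\label{tail}
f\geq0,\quad f=0\ \text{ in }B_{r/2}\quad\Longrightarrow\quad\av{f}_{r/q}\leq\frac{\varepsilon_1}{2}\av{f}_r.
\end{equation}
Let $n$ be the largest integer such that $q^n\leq t^{\beta/(4d)}$, and define $R$ by $R^\alpha\sum_{j=0}^{n-1}q^{-\alpha j}=t$. Then $t/2\leq R^\alpha\leq t$, and $R\geq t$ because $t$ is large. For $0\leq j\leq n$ we set
$$\varrho_j=q^{-j}R,\qquad T_j=\sum_{i<j}\varrho_i^\alpha,\qquad\omega_j=(1-\kappa/2)^j,\qquad\pi_j=2jR^{-\beta/2},\qquad\mu_j=\delta_{\eta_0}S(T_j).$$
Thus $T_n=t$ and, since $n\leq C\log R$,
\begin{equation}\label{scales}
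\varrho_j\geq R^{1-\beta/(4d)}\geq R^{1/2},\qquad\omega_j\geq q^{-n}\geq R^{-\beta/4},\qquad\pi_j\leq\kappa\omega_j/8.
\end{equation}
By Lemma \ref{Lv} in the Appendix, the variance of $\av{\eta}_{\varrho_j}$ under $\mu_j$ is at most $CR^{d+\alpha}\varrho_j^{-2d}\leq CR^{-7\beta}$. Under any $\nu_b$ it is at most $C\varrho_j^{-d}\leq CR^{-7\beta}$. In both cases,
\begin{equation}\label{cheb}
\Pb\left(\big|\av{\eta}_{\varrho_j}-\E\av{\eta}_{\varrho_j}\big|>R^{-\beta}\right)\leq CR^{-5\beta}.
\end{equation}

We say that $b\geq0$ is an {\it upper level at stage $j$} if there is a coupling $(\eta,\xi)$ of $\mu_j$ and $\nu_b$ such that, with probability at least $1-\pi_j$,
\begin{equation}\label{level}
\eta\leq\xi\ \text{ in }B_{\varrho_j}\qquad\text{and}\qquad\av{(\eta-\xi)_+}_{\varrho_j}\leq\varepsilon_1\omega_j.
\end{equation}
A {\it lower level} $a\leq1$ is defined in the same way, by a coupling of $\mu_j$ and $\nu_a$, with $\eta$ and $\xi$ interchanged in (\ref{level}). Every $b\geq1$ is an upper level and every $a\leq0$ is a lower level, at all stages. Let $m_j$ be the mean of $\av{\eta}_{\varrho_j}$ under $\mu_j$.\medskip

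\noindent{\it Step 2. Passage to the next scale.} Let $j<n$, write $\omega=\omega_j$, and let $b$ be an upper level at stage $j$. We claim that:\smallskip

\noindent(i) $b'=b+\kappa\omega/2$ is an upper level at stage $j+1$;\smallskip

\noindent(ii) if $m_j\leq b-\omega/2$, then $b'=b-\kappa\omega$ is an upper level at stage $j+1$.\smallskip

Put $\delta=\kappa\omega/8$ in case (i) and $\delta=\omega/8$ in case (ii). In both cases
\begin{equation}\label{gap}
b'-m_j\geq2\delta,\qquad\varrho_j^{-\beta}\leq\delta\leq\omega.
\end{equation}
Indeed, (\ref{level}) and (\ref{scales}) give $m_j\leq b+\varepsilon_1\omega+\pi_j\leq b+\kappa\omega/4$, which yields the first inequality in case (i). In case (ii) it holds because $\kappa\leq1/4$. The bounds on $\delta$ follow from (\ref{scales}).

There is nothing to prove if $b'\geq1$, so we assume that $b'\in(0,1)$. Take the coupling $(\eta,\xi)$ in (\ref{level}). By adding particles to $\xi$ independently in case (i), or deleting particles independently in case (ii), we obtain a configuration $\xi'$ with law $\nu_{b'}$. We apply (\ref{cheb}) to $\eta$, $\xi$ and $\xi'$. Outside an event of probability $\pi_j+CR^{-5\beta}$, we then have (\ref{level}) and
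$$\av{\xi'-\eta}_{\varrho_j}\geq2\delta-2R^{-\beta}\geq\delta,$$
together with
$$\av{(\eta-\xi')_+}_{\varrho_j}\leq\begin{cases}\varepsilon_1\omega=\varepsilon_0\delta&\text{in case (i)},\\[1mm]\varepsilon_1\omega+\kappa\omega+2R^{-\beta}\leq3\kappa\omega\leq\varepsilon_0\delta&\text{in case (ii)}.\end{cases}$$
We now run the coupling of Theorem A at scale $\varrho_j$, from $(\eta,\xi')$, for the time $\varrho_j^\alpha$. The resulting pair has marginals $\mu_{j+1}$ and $\nu_{b'}$, since $\nu_{b'}$ is stationary. It satisfies (\ref{conA}) at scale $\varrho_j$ outside an event of probability
$$\pi_j+CR^{-5\beta}+\varrho_j^{-\beta}\leq\pi_{j+1}.$$
We have $B_{\varrho_{j+1}}\subset B_{\varrho_j/2}$ and $\varepsilon_1\delta/2\leq\varepsilon_1\omega_{j+1}$. Hence (\ref{tail}) shows that (\ref{level}) holds at stage $j+1$, and the claim is proved.

The same proof applies to a lower level $a$, with the Bernoulli configuration as the first marginal in Theorem A. It shows that $a-\kappa\omega/2$ is a lower level at stage $j+1$, and that so is $a+\kappa\omega$ if $m_j\geq a+\omega/2$.\medskip

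\noindent{\it Step 3. Iteration.} We start from $a_0=0$ and $b_0=1$. Suppose that $a_j$ and $b_j=a_j+\omega_j$ are a lower and an upper level at stage $j$. We set
$$(a_{j+1},b_{j+1})=\begin{cases}(a_j-\kappa\omega_j/2,\ b_j-\kappa\omega_j)&\text{if }m_j\leq(a_j+b_j)/2,\\[1mm](a_j+\kappa\omega_j,\ b_j+\kappa\omega_j/2)&\text{otherwise}.\end{cases}$$
By Step 2 these are a lower and an upper level at stage $j+1$, and their difference is $\omega_{j+1}$.

At stage $n$ we have $\mu_n=\delta_{\eta_0}S(t)$ and $\pi_n\leq\omega_n$. The two couplings give
$$\bar a_n-\pi_n\leq\E^{\eta_0}\eta_t(y)\leq\bar b_n+\pi_n\qquad\forall\,y\in B_{\varrho_n}.$$
In particular $|\rho-\bar b_n|\leq2\omega_n$. Under the upper coupling, for $y\in B_{\varrho_n}$,
$$\Pb\left(\eta(y)\neq\xi(y)\right)=\E\left[\xi(y)-\eta(y)\right]+2\,\Pb\left(\eta(y)>\xi(y)\right)\leq\omega_n+3\pi_n\leq4\omega_n.$$
Therefore the restrictions of $\mu_n$ and $\nu_\rho$ to any set $A\subset B_{\varrho_n}$ can be coupled so that they differ with probability at most $6\omega_n|A|$. By the choice of $n$, $\omega_n\leq Ct^{-\gamma_1}$ for some $\gamma_1=\gamma_1(d,\alpha,\Lambda)>0$. Since $\varrho_n\geq t^{1/2}$, we obtain (\ref{conB}) with $\gamma=\min\{\gamma_1/(d+1),1/2\}$.\qeda

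\subsection{Proof of Theorem C}

Let $\mu$ be a probability measure on $X$, and let $\varpi_t$ be the image of $\mu$ under the continuous map $\eta_0\mapsto\E^{\eta_0}\eta_t(0)$. We integrate (\ref{conB}) with respect to $\mu$. For every local function $f$ and all large $t$, this gives
\begin{equation}\label{mix}
\left|\int f\,d(\mu S(t))-\int_0^1\Big(\int f\,d\nu_\rho\Big)\varpi_t(d\rho)\right|\leq C\|f\|_\infty t^{-\gamma}.
\end{equation}
The measures $\varpi_t$ range over a weakly compact set, and $\int f\,d\nu_\rho$ is a polynomial in $\rho$. This proves (ii). If $\mu$ is stationary, it is its own limit point, so it is a mixture of Bernoulli measures. Conversely, every such mixture is stationary, and (i) follows. Assertion (iii) is (\ref{mix}) with $\mu=\delta_{\eta_0}$.\qeda

\Remark The measures $\nu_\rho$ are mutually singular by the law of large numbers. Hence they are exactly the extremal stationary measures.

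\section{Initial configurations with a given density}

\subsection{Annihilation of discrepancies}

Condition (\ref{dens}) says nothing about the microscopic structure of $\eta_0$, so Theorem A does not apply at time $0$. The next lemma shows that it applies later.

\begin{lemma}\label{La}
Assume that $\eta_0$ has asymptotic density $\rho$. Let $\xi_0$ have law $\nu_\rho$, and let $(\eta_t,\xi_t)$ be the basic coupling. Then
$$\lim_{R\to\infty}\E\av{\,|\eta_{R^\alpha}-\xi_{R^\alpha}|\,}_R=0.$$
\end{lemma}
\Proof We treat the excesses; the proof for the deficits is the same. Let $U(t)=\E\av{u_t}_R$ and $D(t)=Z_R^{-1}\E\,\mathcal A_t(\Phi_R)$. By (\ref{w1}), $U'\leq CR^{-\alpha}U-D$. Since $0\leq U\leq1$, it follows that
\begin{equation}\label{a1}
U(t)\geq c\,U(R^\alpha)\quad\forall\,t\leq R^\alpha,\qquad\int_0^{R^\alpha}D(t)\,dt\leq C.
\end{equation}
Let $\ell\leq R$ be a positive integer. Denote by $[f]_z$ the average of $f$ over $Q_\ell(z)$, and set $\chi_z=\Phi_R(Q_\ell(z))/Z_R$, so that $\sum_z\chi_z=1$. The values of $\Phi_R$ on any one of these cubes are comparable. We keep in $\mathcal A$ only the pairs of sites which lie in the same cube, and we use $[u]_z[v]_z\geq[u]_z^2-|[\eta-\xi]_z|$. Jensen's inequality then gives
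$$D(t)\geq c\ell^{-\alpha}\sum_z\chi_z\E\,[u_t]_z[v_t]_z\geq c\ell^{-\alpha}\Big(c\,U(t)^2-\sum_z\chi_z\E\big|[\eta_t-\xi_t]_z\big|\Big).$$
Since $\xi_t$ has law $\nu_\rho$, we have $\E|[\xi_t]_z-\rho|\leq\ell^{-d/2}$. Since $\alpha<1$, the total rate of the jumps into or out of a cube of side $\ell$ is at most $C\ell^{d-\alpha}$. Hence $\E|[\eta_t-\eta_0]_z|\leq Ct\ell^{-\alpha}$. With $\Delta=\sum_z\chi_z|[\eta_0]_z-\rho|$, we obtain for $t\leq R^\alpha$
\begin{equation}\label{a2}
D(t)\geq c\ell^{-\alpha}\left(c\,U(R^\alpha)^2-\Delta-\ell^{-d/2}-Ct\ell^{-\alpha}\right).
\end{equation}

Fix $\varepsilon\in(0,1)$ and an integer $N\geq1$. For $1\leq i\leq N$ we use (\ref{a2}) with $\ell=\lfloor2^{-i}R\rfloor$ on the time interval
$$\varepsilon(2^{-i-1}R)^\alpha<t\leq\varepsilon(2^{-i}R)^\alpha.$$
These intervals are disjoint. The $i$-th one has length at least $c\varepsilon\ell^\alpha$, and on it $t\ell^{-\alpha}\leq C\varepsilon$. For fixed $i$, $\chi_z$ is bounded by a multiple of $(1+|z|)^{-d-\alpha}$, uniformly in $R$. So $\Delta\to0$ as $R\to\infty$, by (\ref{dens}) and dominated convergence. Summing over $i$ and using (\ref{a1}), we get
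$$\limsup_{R\to\infty}U(R^\alpha)^2\leq C\varepsilon+\frac{C}{N\varepsilon}.$$
We conclude by letting $N\to\infty$ and then $\varepsilon\to0$.\qeda

\subsection{Proof of Theorem D}

By Theorem C (iii), it is enough to show that $\E^{\eta_0}\eta_t(0)\to\rho$. Suppose that $\rho<1$, and fix $\delta>0$ with $\rho+2\delta\leq1$. Let $(\eta,\xi)$ be the pair of Lemma \ref{La} at time $R^\alpha$. We add particles to $\xi$ independently, so as to obtain $\xi'\geq\xi$ with law $\nu_{\rho+2\delta}$. As $R\to\infty$,
$$\av{\xi'-\xi}_R\to2\delta\qquad\text{and}\qquad\av{|\eta-\xi|}_R\to0\qquad\text{in probability}.$$
Hence $(\eta,\xi')$ satisfies (\ref{hypA}) with probability tending to $1$. By Theorem A and the stationarity of $\nu_{\rho+2\delta}$,
$$\limsup_{R\to\infty}\E^{\eta_0}\eta_{2R^\alpha}(0)\leq\rho+2\delta.$$
Since $\delta$ is arbitrary, $\limsup_{t\to\infty}\E^{\eta_0}\eta_t(0)\leq\rho$. This inequality is trivial if $\rho=1$. The lower bound is obtained in the same way, by deleting particles from $\xi$.\qeda

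\section{Appendix: a variance estimate}

The following estimate was used in the proof of Theorem B. It allows the levels $a_j,b_j$ to be chosen deterministically.

\begin{lemma}\label{Lv}
Assume (\ref{H1}). If $1\leq r\leq R$ and $t\leq2R^\alpha$, then for every $\eta_0\in X$,
$${\rm Var}^{\eta_0}\big(\eta_t(\Phi_r)\big)\leq CR^{d+\alpha}.$$
\end{lemma}
\Proof Let $F(\eta)=\eta(\Phi_r)$ and $G_\tau=S(\tau)F$ for $0\leq\tau\leq t$. Let $\eta\geq\xi$ differ only at the site $x$. The basic coupling preserves their order. Since $\Phi_r\leq\Phi_R$, (\ref{w1}) gives
$$0\leq G_\tau(\eta)-G_\tau(\xi)\leq\E\,u_\tau(\Phi_R)\leq e^{C\tau R^{-\alpha}}\Phi_R(x)\leq C\Phi_R(x).$$
Thus $G_\tau$ and $G_\tau^2$ have summable oscillations, and they belong to the domain of $L$. Moreover,
$$\Gamma(G_\tau):=LG_\tau^2-2G_\tau LG_\tau\leq C\sum_{x\neq y}p(x,y)\left(\Phi_R(x)+\Phi_R(y)\right)^2\leq CR^d.$$
Differentiating $S(t-\tau)G_\tau^2$ with respect to $\tau$, we find
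$$S(t)F^2-(S(t)F)^2=\int_0^tS(t-\tau)\Gamma(G_\tau)\,d\tau\leq CtR^d,$$
which is the claim.\qeda

\end{document}
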